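\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem*{FMT}{First Main Theorem}
\newtheorem*{SMT}{Second Main Theorem}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\Tate}{\mathrm{T}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
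\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Functoriality, Smith theory, and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an automorphism of prime order $p$ of a semisimple group $G$, with connected fixed subgroup. Treumann and Venkatesh lift mod $p$ Hecke eigenclasses from $G^\sigma$ to $G$. The classes they produce may be torsion. We show that the lift of a discrete series cusp form of regular weight is always the reduction of a cusp form in characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a semisimple group over a number field $F$. Let $\sigma$ be an $F$-automorphism of prime order $p$ such that $H=G^\sigma$ is connected, and put $k=\overline{\mathbf F}_p$. Treumann and Venkatesh \cite{TV} construct a homomorphism $\br$ from the unramified Hecke algebra of $G$ to that of $H$, in characteristic $p$. Their main theorem says that if a system of Hecke eigenvalues $\chi$ occurs in the mod $p$ cohomology of the congruence subgroups of $H$, then its \emph{lift}
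\[
\chi^G=\chi\circ\br
\]
occurs in that of $G$. It does not attach a classical automorphic form to $\chi^G$, even when $\chi$ comes from one. The aim of this paper is to do so.

Fix an isomorphism $\C\simeq\C_p$. If a cuspidal representation $\pi$ is cohomological for an irreducible algebraic representation $V$, its Hecke eigenvalues are $p$-integral, and we write $\chi_\pi$ for their reduction. We say that $\pi$ has \emph{regular weight} if the highest weight of $V$ is regular. We prove (see Theorem \ref{main}):

\begin{FMT}
Let $\pi$ be a cuspidal automorphic representation of $H$ of regular weight, with $\pi_\infty$ square-integrable. Then there is a cohomological cuspidal automorphic representation $\Pi$ of $G$, of regular weight, such that
\[
\chi_\Pi=\chi_\pi\circ\br
\]
at all but finitely many places. If $H$ is semisimple, one can take $\Pi\circ\sigma\simeq\Pi$.
\end{FMT}

Nothing is assumed about $p$, about $\chi_\pi$, or about the finite components of $\pi$, and $G$ need not have discrete series. The theorem is not a case of functoriality in characteristic zero. For example, it applies to $\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}$ with $p=2$, although for $n\ge3$ there is no nontrivial algebraic homomorphism $\mathrm{SO}_{2n+1}(\C)\to\mathrm{PGL}_{2n}(\C)$. It also applies to $\mathrm G_2\subset\mathrm{Spin}_8$ with $p=3$, and when $H$ is a torus that is compact at infinity.

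\subsection{The mass of an eigensystem}
Say that $\chi$ has \emph{positive mass} if the $\chi$-part of the mod $p$ cohomology has nonzero Euler characteristic at all sufficiently small levels. Suppose that $H(F_\infty)$ has a compact maximal torus. We prove the First Main Theorem with any $\chi$ of positive mass in place of $\chi_\pi$. When $H(F_\infty)$ is compact, this covers every mod $p$ automorphic form. In general, Theorem \ref{mass} shows that the following have positive mass:
\begin{itemize}
\item the reduction of a cusp form of regular weight;
\item the reduction of any system of eigenvalues, of any weight, whose multiplicity in the alternating sum of the cohomology groups is nonzero;
\item any system induced from one of positive mass on a Levi subgroup.
\end{itemize}
It also shows that every system of positive mass comes from a cusp form. The last item therefore gives congruences between Eisenstein series and cusp forms, on groups that need not have Shimura varieties.

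\subsection{An exact form of the lifting theorem}
Let $X$ be the locally symmetric space of $G$ at a $\sigma$-stable level that is small in the sense of \S\ref{levels}. Then $X^\sigma$ is a disjoint union of locally symmetric spaces of inner forms of $H$, and the Hecke algebra of $H$ acts on all of them. We prove (see Theorem \ref{exact}):

\begin{SMT}
For every $\sigma$-fixed system $\psi$ of mod $p$ eigenvalues for $G$, and every $j$,
\begin{align*}
\sum_{i\ge j}\dim H^i(X,k)_\psi&\ \ge\ \sum_{\chi^G=\psi}\ \sum_{i\ge j}\dim H^i(X^\sigma,k)_\chi,\\
\sum_i(-1)^i\tr\big(\sigma\mid H^i(X,\C)_\psi\big)&\ =\ \sum_{\chi^G=\psi}\ \sum_i(-1)^i\dim H^i(X^\sigma,k)_\chi .
\end{align*}
\end{SMT}

The inequality contains the lifting theorem of \cite{TV} and adds multiplicities and degrees. It also treats the remaining components of $X^\sigma$, whose compatibility with Hecke operators is asked about in \cite[\S1.4(v)]{TV}.

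The equality is our route to characteristic zero. Three further things are needed to reach the First Main Theorem. The term belonging to $\chi_\pi$ must be nonzero, despite the Eisenstein cohomology of $H$. The different inner forms must not cancel. Finally, the Eisenstein cohomology of $G$ must be removed without changing $\psi$.

\subsection{Discussion}
Homomorphisms of dual groups inducing $\br$ were constructed in \cite{TV} in most cases where $G$ is simply connected and $H$ is semisimple. Feng \cite{Feng} has since given a uniform construction and proved local functoriality. These are results in characteristic $p$. We do not use them, but they describe $\chi^G$ in terms of Satake parameters.

Lefschetz numbers of automorphisms are a classical source of cohomology; see Rohlfs \cite{Rohlfs}. Borel, Labesse and Schwermer \cite{BLS} combined them with the Steinberg representation to construct $\sigma$-invariant cusp forms; see also \cite{BS,CC}. Our use of the building and of Kottwitz signs follows this line of work, and the way we remove Eisenstein classes in \S\ref{building} is that of \cite{BFG}. The new feature is that the Hecke eigenvalues are prescribed mod $p$. The equality in the Second Main Theorem is an analogue of Brauer's second main theorem for finite groups.

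Up to normalization, the mass is the rank of localized completed homology, whose relation to $L^2$-Betti numbers is explained in \cite{CE}. Urban \cite{Urban} (see also \cite{Gulotta}) used Franke's work to isolate the cuspidal part of an Euler characteristic, as we do in \S\ref{secmass}. Eisenstein congruences have been obtained by other methods on Shimura varieties \cite{Scholze} and on definite groups \cite{MW}.

\subsection{Open questions}
Our results stop short in three ways.
\begin{itemize}
\item[(i)] We obtain nothing in characteristic zero when $H$ has no discrete series modulo its split center. Every mass then vanishes.
\item[(ii)] When $H$ has discrete series, we do not know whether every system occurring in mod $p$ cohomology has positive mass. A positive answer would extend the First Main Theorem to all weights and to torsion classes.
\item[(iii)] We do not prove $\Pi\circ\sigma\simeq\Pi$ when $H$ has a central torus.
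\end{itemize}

\subsection{Plan of the paper}
\S\ref{secnot} fixes notation and \S\ref{sectate} recalls two facts about Tate cohomology. \S\ref{secfix} proves the Second Main Theorem. \S\ref{secmass} studies the mass and does not involve $\sigma$. \S\ref{seccusp} proves the First Main Theorem.

\section{Notation}\label{secnot}

\subsection{Coefficients}
Let $\Lambda\subset\C_p=\C$ be the ring of Witt vectors of $k$. By restriction of scalars we may assume that $F=\Q$, and we do so from now on.

\subsection{Groups and levels}\label{levels}
Let $M$ be a connected reductive group over $\Q$, with maximal split central torus $A_M$. Let $D_M$ be the quotient of $M(\R)$ by a maximal compact subgroup. We call $M$ \emph{equal-rank} if $(M/A_M)(\R)$ has a compact maximal torus. In that case $q(M)=\frac12(\dim D_M-\dim A_M)$ is an integer.

Fix a prime $\ell_0\nmid2p$. A level is an open compact subgroup $U=\prod U_\ell$ of $M(\Af)$. It is \emph{small} if $U_{\ell_0}$ is trivial modulo $\ell_0$ on some lattice in a faithful representation. This property passes to conjugates, to subgroups, and to Levi quotients of parabolic subgroups. \emph{All our levels are small.} Thus $U_{\ell_0}$ is torsion-free and pro-$\ell_0$, and the action defining
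\[
[M]_U=M(\Q)\backslash(D_M\times M(\Af)/U)
\]
is free. This manifold has the homotopy type of a finite complex.

\subsection{Hecke algebras}\label{hecke}
Let $S\ni p,\ell_0$ be a finite set of primes, and let $\A^S$ be the ring of finite adeles away from $S$. We fix a product $U^S\subset M(\A^S)$ of hyperspecial subgroups, and vary levels only at $S$. Put $\Omega_M=M(\A^S)/U^S$. Let $\cH_M$ be the commutative ring of $M(\A^S)$-invariant kernels $\Omega_M\times\Omega_M\to\Z$ supported on finitely many orbits. By the Cartan decomposition, the integral points of the adjoint group act trivially on $\cH_M$.

An \emph{eigensystem} is a ring homomorphism $\chi:\cH_M\to k$. When we enlarge $S$, we restrict $\chi$. For a Hecke module $N$ over $k$ or $\Lambda$, we write $N_\chi$ for its localization at $\chi$. Over $\C$, we write $N_\chi$ for the sum of the generalized eigenspaces whose eigenvalues reduce to $\chi$.

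\subsection{Local systems}\label{local}
Let $V$ be an algebraic representation of $M$ over $\C$, or a smooth finite-dimensional representation of $U_p$ over $k$. It defines a local system on $[M]_U$, and $\cH_M$ acts on its singular cochains as in \cite[\S2.11]{TV}. Put
\[
e(U,V,\chi)=\sum_i(-1)^i\dim H^i([M]_U,V)_\chi .
\]
An algebraic $V$ has a $U_p$-stable lattice over a finite extension of $\Lambda$. If $\overline V$ is its reduction, then $e(U,V,\chi)=e(U,\overline V,\chi)$ by universal coefficients. We call $V$ \emph{regular} if all its irreducible constituents have regular highest weight.

Let $\rho$ be half the sum of the positive roots, and $m$ their number. Let $E_n$ be the irreducible representation of highest weight $2n\rho$. It occurs exactly once in $(\bigwedge^m\mathrm{Lie}\,M)^{\otimes n}$. Hence it is defined over $\Q$ and carries an action of $\mathrm{Aut}(M)$. By Weyl's formula its character is
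\begin{equation}\label{En}
\prod_{\alpha>0}\ (\alpha^{-n}+\alpha^{-n+1}+\dots+\alpha^{n}).
\end{equation}
For any $V$, the product $V\otimes E_n$ is regular when $n$ is large. If $p\mid n$ then $\dim E_n\equiv1\pmod p$, so a $\Q$-automorphism of order $p$ has nonzero trace on $E_n$.

\section{Tate cohomology}\label{sectate}

\subsection{}
For a complex $C$ of $\Lambda[\sigma]$-modules with bounded cohomology, let $\Tate^i(C)$, $i\in\Z/2$, be its Tate hypercohomology. These groups are killed by $p$, and an exact triangle gives an exact hexagon. For a finite-dimensional graded vector space $N$ with an action of $\sigma$, put $\Lef(\sigma,N)=\sum(-1)^i\tr(\sigma\mid N^i)$.

\begin{lemma}\label{herbrand}
If $H^*(C)$ is finitely generated over $\Lambda$, then
\[
\Lef(\sigma,H^*(C)[1/p])=\dim_k\Tate^0(C)-\dim_k\Tate^1(C).
\]
\end{lemma}
\begin{proof}
This is the theory of the Herbrand quotient. Both sides are additive, so we may assume that $C$ is a module. Both vanish on modules of finite length, so they depend only on $C[1/p]$. The $p$th cyclotomic polynomial is irreducible over $\Lambda[1/p]$. It therefore suffices to check $C=\Lambda$ and $C=\Lambda[\sigma]$, where both sides equal $1$ and $0$ respectively.
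\end{proof}

\subsection{Localization}\label{localization}
Let $\sigma$ act smoothly on a manifold $X$, and let $\cV$ be an equivariant local system of $\Lambda$-modules. Write $\Tate^*(X,\cV)$ for the Tate hypercohomology of its cochains. Then restriction
\[
\Tate^*(X,\cV)\to\Tate^*(X^\sigma,\cV)
\]
is an isomorphism \cite[VII.10]{Brown}. Indeed, for an equivariant triangulation, the relative cochains form a bounded complex of modules coinduced from the trivial group.

\section{The Brauer homomorphism and the fixed locus}\label{secfix}

In this section $G$ may be any connected reductive group, with $H=G^\sigma$ connected. Put $\tG=G\rtimes\langle\sigma\rangle$.

\subsection{The Brauer homomorphism}\label{brauer}
The conjugacy class $J\subset G\sigma$ of $\sigma$ is closed, and $G\to J$ is an $H$-torsor. Choose $S$ so large that these statements hold over $\Z[1/S]$, for reductive models of $G$ and $H$. Put $K_\ell=G(\Z_\ell)$ for $\ell\notin S$. Lang's theorem and Hensel's lemma give:
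\begin{equation}\label{lang}
\text{for $\ell\notin S$, each element of $J(\Q_\ell)\cap K_\ell\sigma$ is $K_\ell$-conjugate to $\sigma$.}
\end{equation}
In particular $\Omega_G^\sigma=\Omega_H$. As in \cite[\S\S4.2--4.3]{TV}, restriction of kernels is a ring homomorphism $\Br:\cH_G^\sigma\to\cH_H/p$, and so is
\[
\br:\cH_G\to\cH_H/p,\qquad \br(h)=\Br\big(h\cdot\sigma(h)\cdots\sigma^{p-1}(h)\big).
\]
By \cite[\S3.4]{TV}, a $\sigma$-fixed eigensystem is the only extension of its restriction to $\cH_G^\sigma$, and $(\chi^G)^{1/p}$ is the $\sigma$-fixed extension of $\chi\circ\Br$.

\subsection{The fixed locus}\label{fixed}
Let $K^p$ be a $\sigma$-stable level away from $p$. Let $\Omega_p$ be a $\tG(\Q_p)$-set with finitely many orbits and open compact stabilizers. The basic example is $G(\Q_p)/K_p$ with $K_p$ stable under $\sigma$. We define $D=D_G$ using a $\sigma$-stable maximal compact subgroup, and put
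\[
\Omega=\Omega_p\times G(\Af^p)/K^p,\qquad X=G(\Q)\backslash(D\times\Omega).
\]
The group $\tG(\Q)$ acts on $D\times\Omega$, so $\sigma$ acts on $X$.

The action of $G(\Q)$ is free. Hence a point of $D\times\Omega$ lying over $X^\sigma$ is fixed by a unique $\theta\in G(\Q)\sigma$, and $\theta^p=1$. Writing $H_\theta$ for the centralizer of $\theta$ in $G$, we get
\[
X^\sigma=\coprod_\theta Y_\theta,\qquad Y_\theta=H_\theta(\Q)\backslash(D^\theta\times\Omega^\theta).
\]
Here $\theta$ runs over the $G(\Q)$-conjugacy classes of elements of order $p$ in $G(\Q)\sigma$ with $\Omega^\theta\neq\emptyset$. We have $D^\theta=D_{H_\theta}$. Arithmetic groups have finitely many conjugacy classes of finite subgroups, so $X^\sigma$ has finitely many components. Thus $H_\theta(\Af)$ has finitely many orbits on $\Omega^\theta$, and $Y_\theta$ is a finite union of spaces $[H_\theta]_U$, one for each orbit.

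Each $\theta$ is conjugate to an element of $K_{\ell_0}\sigma$. As $K_{\ell_0}$ is pro-$\ell_0$, Sylow's theorem shows that $\theta\in J(\Q)$. So $H_\theta$ is an inner form of $H$. By \eqref{lang} we have $\theta=g\sigma g^{-1}$ in $\tG(\A^S)$, for some $g\in G(\A^S)$ that is unique modulo $H(\A^S)$. Then $\Omega_G^\theta=g\Omega_H$. This identifies $\cH_{H_\theta}$ with $\cH_H$, compatibly with restriction of kernels from $\Omega_G$.

Let $V$ be an algebraic representation of $\tG$ over $\Q$. Choose lattices $V_\omega\subset V\otimes\Q_p$, for $\omega\in\Omega_p$, equivariantly for $\tG(\Q_p)$. The modules $V_\omega\otimes\Lambda$ form a $\sigma$-equivariant local system $\cV$ on $X$.

\begin{lemma}\label{compat}
For $h\in\cH_G^\sigma$, the isomorphism $\Tate^*(X,\cV)\to\Tate^*(X^\sigma,\cV)$ carries $h$ to $\Br(h)$. The same holds with coefficients in $k$.
\end{lemma}
\begin{proof}
For $x\in D^\theta\times\Omega^\theta$, let $x^S\in\Omega_G^\theta$ be its component away from $S$. Put
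\[
Z=H_\theta(\Q)\backslash\{(x,y): y\in\Omega_G,\ h(x^S,y)\ne0\}.
\]
This is a finite covering of $Y_\theta$, and $\theta$ acts on it. Replacing $x^S$ by $y$ gives an equivariant map $Z\to X$. On cochains, $h$ followed by restriction to $Y_\theta$ equals pullback to $Z$ followed by the transfer weighted by $h$.

The covering is the disjoint union of $Z^\theta$ and a part on which $\theta$ acts freely. The free part has no Tate cohomology, by \S\ref{localization}. The part $Z^\theta$ contributes restriction to $Y_\theta$ followed by the kernel $h|_{\Omega_G^\theta\times\Omega_G^\theta}$.
\end{proof}

\begin{theorem}\label{exact}
Let $\psi$ be a $\sigma$-fixed eigensystem for $G$. Then
\begin{enumerate}
\item[(a)] $\sum_{i\ge j}\dim H^i(X,k)_\psi\ge\sum_{\chi^G=\psi}\sum_{i\ge j}\dim H^i(X^\sigma,k)_\chi$ for every $j$;
\item[(b)] $\Lef(\sigma,H^*(X,V)_\psi)=\sum_\theta\sum_{\chi^G=\psi}\Lef(\theta,H^*(Y_\theta,V)_\chi)$.
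\end{enumerate}
\end{theorem}
\begin{proof}
Put $\psi_0=\psi^{1/p}$. The Frobenius of $\Lambda$ acts semilinearly on cohomology and commutes with $\sigma$ and $\cH_G$. It carries the $\psi_0$-part to the $\psi$-part. The traces in (b) are integers, so we may replace $\psi$ by $\psi_0$ on the left of both statements. By \S\ref{brauer}, localizing at $\psi_0|_{\cH_G^\sigma}$ picks out the $\psi_0$-part on $X$, and the sum of the $\chi$-parts with $\chi^G=\psi$ on $X^\sigma$. Part (b) now follows from Lemmas \ref{compat} and \ref{herbrand}.

For (a), let $C$ and $C'$ be the $k$-valued cochains of $X$ and $X^\sigma$. The isomorphism $\Tate^0(C)\to\Tate^0(C')$ induces a surjection of $\cH_G^\sigma$-modules
\[
\Tate^0(C)/\mathrm{im}\,\Tate^0(\tau_{<j}C)\longrightarrow\Tate^0(C')/\mathrm{im}\,\Tate^0(\tau_{<j}C').
\]
The source embeds in $\Tate^0(\tau_{\ge j}C)$, which is filtered by subquotients of the groups $H^i(C)$, one for each $i\ge j$. The target has the same composition factors as $\bigoplus_{i\ge j}H^i(C')$, since $\sigma$ acts trivially on $C'$. Now localize.
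\end{proof}

\section{The mass of an eigensystem}\label{secmass}

Let $M$ be connected and reductive, and fix a Haar measure on $M(\Q_p)$.

\begin{lemma}\label{mu}
For $U_p$ pro-$p$, the number $\mu(U^p,\chi)=\vol(U_p)\,e(U^pU_p,k,\chi)$ is independent of $U_p$. Moreover:
\begin{enumerate}
\item[(a)] Let $U_p$ be arbitrary. Let $W$ be a $\Q$-linear combination of algebraic representations whose character vanishes at each $u\ne1$ in $U_p$ of finite order prime to $p$. Then $e(U,W,\chi)=\dim W\cdot\mu(U^p,\chi)/\vol(U_p)$.
\item[(b)] If $M$ is not equal-rank, then $\mu=0$. If it is, then $(-1)^{q(M)}\mu(U^p,\chi)$ is nonnegative, and does not decrease when $U^p$ shrinks.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_p'$ be a sufficiently small open normal pro-$p$ subgroup of $U_p$. By Brauer characters, $\overline W$ equals $\dim W/[U_p:U_p']$ times $k[U_p/U_p']$ in the rational Grothendieck group. By Shapiro's lemma,
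\[
e(U,W,\chi)=\dim W\cdot e(U^pU'_p,k,\chi)/[U_p:U_p'].
\]
This proves the independence (take $W$ trivial) and (a).

For (b), let $U_p(r)$ be the principal congruence subgroups in a faithful representation. By L\"uck's approximation theorem \cite{Luck}, $\vol(U_p(r))\dim H^i([M]_{U^pU_p(r)},\C)$ tends to a linear combination of the $i$th $L^2$-Betti numbers of arithmetic subgroups $\Gamma\subset M(\Q)$. If the center of $(M/A_M)(\R)$ is noncompact, then $\Gamma$ has infinite center and these numbers vanish \cite{CG}. Otherwise $\Gamma$ is a lattice in $M_{\mathrm{ad}}(\R)$, and they vanish unless $M$ is equal-rank and $i=q(M)$ \cite{Borel,Gaboriau}. So $\mu=0$ if $M$ is not equal-rank, and otherwise
\[
(-1)^{q(M)}\mu(U^p,\chi)=\lim_r\ \vol(U_p(r))\dim H^{q(M)}([M]_{U^pU_p(r)},\C)_\chi .
\]
Pullback to a finite cover is injective on complex cohomology, which gives the last assertion.
\end{proof}

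We say that $\chi$ has \emph{positive mass} if $\mu(U^p,\chi)\ne0$ for some $U^p$. This property is preserved by enlarging $S$, and by replacing $\chi$ with $\chi^{1/p}$.

\subsection{Eisenstein cohomology}\label{franke}
Put $H^*(M,V)=\varinjlim_UH^*([M]_U,V)$. Let $V$ be irreducible, with regular highest weight $\lambda$. For a standard parabolic subgroup $P=LN$, Kostant's theorem gives $H^j(\mathrm{Lie}\,N,V)=\bigoplus V_w$. The sum is over the minimal coset representatives $w\in W^P$ of length $l(w)=j$, and $V_w$ is the irreducible representation of $L$ of highest weight $w(\lambda+\rho)-\rho$. It is again regular. Put $\nu_w=-w(\lambda+\rho)|_{A_L}$. Induction will always be unnormalized. We use two known results.

\begin{itemize}
\item[(F)] $H^*(M,V)$ is computed by a complex of smooth $M(\Af)$-modules that is the direct sum of a cuspidal and an Eisenstein subcomplex. Both are natural for automorphisms of $(M,V)$. The Eisenstein subcomplex has a finite filtration whose associated graded has cohomology
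\[
\bigoplus_{(P,w)\in\cE}\Ind_{P(\Af)}^{M(\Af)}H^{*-l(w)}_\cusp(L,V_w).
\]
Here $\cE$ is a set of pairs with $P\ne M$ and $\nu_w$ in the closed positive chamber. It contains every such pair with $\nu_w$ in the open chamber.
\item[(D)] If $M$ is equal-rank, $H^*_\cusp(M,V)$ is concentrated in degree $q(M)$. A cuspidal $\pi$ contributes exactly when $\pi_\infty$ is square-integrable modulo the center and has the infinitesimal and central characters of $V^\vee$.
\end{itemize}
Statement (F) is due to Franke \cite[Theorems 14, 18, 19]{Franke}; see also \cite{LS}. His formula involves the discrete spectrum of $L$, but in regular weight only cusp forms contribute, by \cite{VZ,Wallach}. On the walls, $\cE$ contains one pair from each class under association. For (D) see \cite{VZ} and \cite[II.5]{BW}.

Take $S$ so large that a maximal split torus of $M$, and representatives of its Weyl group, extend to a reductive model over $\Z[1/S]$ defining $U^S$. We consider only parabolic subgroups containing this torus. The ring $\cH_M$ acts on induced modules through the constant term $\cH_M\to\cH_L$. For an eigensystem $\eta$ of $L$, we write $\eta^P$ for its pullback to $\cH_M$.

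\subsection{Real roots}\label{real}
Suppose that $M$ and a proper Levi subgroup $L$ are both equal-rank. Choose a maximal torus $T\subset L_\R$ with $(T/A_L)(\R)$ compact. Complex conjugation permutes the roots of $T$ in $M$ and preserves their restrictions to $A_L$. A root is \emph{real} if it is fixed; its coroot then takes values in $A_L$. Real roots exist, because $T$ is not maximally compact in $M$. The Cayley transform in a real root $\alpha$ gives a maximal torus with split part $(A_L\cap\ker\alpha)^\circ$. See \cite[VI.7]{Knapp}.

\begin{lemma}\label{sign}
Suppose that $M$ and $L$ are equal-rank, that $P=LN$ is a maximal proper parabolic subgroup, and that $V=E_1$. Then no $\nu_w$ lies on the wall, and
\[
(-1)^{q(M)-q(L)}\sum_{w:\ (P,w)\in\cE}(-1)^{l(w)}\dim V_w>0 .
\]
\end{lemma}
\begin{proof}
As $\dim A_L/A_M=1$, there is exactly one real root $\alpha$ in $N$. The other roots in $N$ form $n$ conjugate pairs. Let $b_1,\dots,b_n>0$ be the values of these pairs on $\alpha^\vee$. Since $\dim D_M=\dim D_L+\dim N$, we have $q(M)-q(L)=n+1$.

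We have $\lambda+\rho=3\rho$ and $\langle w\rho,\alpha^\vee\rangle\ne0$. So $\nu_w$ is not on the wall, and $(P,w)\in\cE$ exactly when $\langle w\rho,\alpha^\vee\rangle<0$. Let $d_w$ be the dimension of the constituent of $H^*(\mathrm{Lie}\,N,\C)$ indexed by $w$. By Weyl's dimension formula, $\dim V_w=3^cd_w$, where $c$ is the number of positive roots of $L$.

Compute the character of $\alpha^\vee$ on the Euler characteristic of $\bigwedge^*(\mathrm{Lie}\,N)^\vee$, and multiply by $x^{\langle\rho,\alpha^\vee\rangle}$. This gives
\[
\sum_{w\in W^P}(-1)^{l(w)}d_w\,x^{\langle w\rho,\alpha^\vee\rangle}=(-1)^n(x-x^{-1})\,g(x),\qquad g(x)=\prod_{i=1}^n(2-x^{b_i}-x^{-b_i}).
\]
Write $g=\sum g_jx^j$, so that $g_j=g_{-j}$. The sum of the coefficients of the negative powers of $x$ on the right telescopes to $(-1)^{n+1}(g_0+g_1)$. Finally
\[
g_0+g_1=\frac1{2\pi}\int_0^{2\pi}g(e^{it})(1+\cos t)\,dt>0,
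\]
because $g$ is nonzero and is nonnegative on the unit circle.
\end{proof}

\begin{theorem}\label{mass}
Let $M$ be equal-rank. The following conditions on an eigensystem $\chi$ are equivalent.
\begin{enumerate}
\item[(a)] $\chi$ has positive mass.
\item[(b)] $\chi=\chi_\pi$ for a cohomological cuspidal $\pi$ of regular weight with a $U^S$-fixed vector.
\item[(c)] $\chi=\eta^P$ for some $P=LN$ and some $\eta$ of positive mass.
\item[(d)] For some $U$ and some algebraic $V$, the virtual $\cH_M$-module $\sum(-1)^iH^i([M]_U,V)_\chi$ is nonzero.
\item[(e)] For some regular $V$, the virtual representation $\sum(-1)^iH^i(M,V)^{U^S}_\chi$ of $M(\Q_S)\times\cH_M$ is nonzero.
\end{enumerate}
\end{theorem}
\begin{proof}
Condition (a) implies (c), with $P=M$. It implies (d) and (e) by Lemma \ref{mu}(a). We prove the other implications by induction on $\dim M$.

\emph{Step 1: growth in the level at $p$.} Fix $U^p$ and put $U(r)=U^pU_p(r)$, for $r\ge2$. For a standard $P=LN$ and a smooth $L(\Af)$-module $C$, we have
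\[
\big(\Ind_{P(\Af)}^{M(\Af)}C\big)^{U(r)}=\bigoplus_gC^{U_g(r)} .
\]
Here $g\in M(\Q_S)$ runs over $P(\Af)\backslash M(\Af)/U(r)$, and $U_g(r)$ is the image in $L$ of $P\cap gU(r)g^{-1}$. The components $g_p$ can be taken in a fixed compact set. There are $\asymp p^{r\dim N}$ of them, and each $U_g(r)_p$ is pro-$p$ of volume $\asymp p^{-r\dim L}$.

Let $b_P(r)$ be the Euler characteristic of the $\chi$-part of this space for $C=H^*(L,\C)$. By Lemma \ref{mu},
\begin{equation}\label{growth}
b_P(r)=t_P(r)\sum_{g^p}\sum_{\eta^P=\chi}\mu(U_g^p,\eta),\qquad 0<t_P(r)\asymp p^{r\dim P}.
\end{equation}
Every nonzero term in the sum has sign $(-1)^{q(L)}$. For $C=H^*(L,W)$ the Euler characteristic is $\dim W\cdot b_P(r)$.

Let $a_P(W,r)$ be the corresponding number for $C=H^*_\cusp(L,W)$, with $W$ regular and irreducible. Apply (F) to $L$ and use transitivity of induction. By induction on $P$, the difference $a_P(W,r)-\dim W\cdot b_P(r)$ is a linear combination of the $b_Q(r)$ with $Q\subsetneq P$, whose coefficients do not depend on $r$. In particular
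\begin{equation}\label{cuspcount}
a_M(V,r)=\dim V\cdot b_M(r)-\sum_{P\ne M}c_P(V)\,b_P(r).
\end{equation}
For $P$ maximal, $c_P(V)=\sum_{(P,w)\in\cE}(-1)^{l(w)}\dim V_w$.

If $\chi$ has positive mass and $U^p$ is small enough, the first term dominates as $r\to\infty$. So (a) implies (b).

For the rest of the proof, suppose that $\chi$ does \emph{not} have positive mass. We show that (b)--(e) fail. Let $\cP$ be the set of $P$ such that $\chi=\eta^P$ for some $\eta$ of positive mass. It is stable under the Weyl group of the maximal split torus, and $M\notin\cP$.

\emph{Step 2: the members of $\cP$ of largest dimension are maximal parabolic subgroups.} Let $P=LN\in\cP$ be non-maximal, with $\chi=\eta^P$. Then $L$ is equal-rank, so \S\ref{real} applies. The real roots cut $X_*(A_L)\otimes\R$ into chambers, one of which contains the chamber of $P$. Choose a generic point $y$ on one of its walls, say $\alpha=0$.

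The point $y$ defines a proper parabolic subgroup $Q$, whose Levi subgroup $L'\supset L$ has $A_{L'}=(A_L\cap\ker\alpha)^\circ$. By the Cayley transform, $L'$ is equal-rank. A point of the chamber near $y$ defines a parabolic subgroup $P'=LN'\subsetneq Q$ containing the same real roots as $P$.

Let $\xi$ be the determinant of the action of $L$ on $\mathrm{Lie}\,N/\mathrm{Lie}(N\cap N')$. The roots in this space come in conjugate pairs, so $\xi$ is positive on $T(\R)$. The normalized constant term does not depend on the parabolic subgroup. Hence $\chi=(\eta')^{P'}$, where $\eta'$ is the twist of $\eta$ by $|\xi|^{\epsilon}$ for a suitable $\epsilon=\pm1$.

By induction $\eta=\chi_\pi$, with $\pi$ cuspidal of regular weight on $L$. The discrete series representation $\pi_\infty$ is induced from $Z_L(\R)L_{\mathrm{der}}(\R)^\circ$, and $\xi$ is positive on this group. So $\pi_\infty\otimes|\xi|^\epsilon\simeq\pi_\infty\otimes\xi^\epsilon$, and $\pi\otimes|\xi|^\epsilon$ is again cohomological of regular weight. By induction, $\eta'$ has positive mass. By induction for $L'$, so does $(\eta')^{P'\cap L'}$. Therefore $Q\in\cP$, and $\dim Q>\dim P$.

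\emph{Step 3: (b) and (c) fail.} Suppose that $\cP\ne\emptyset$. Choose $U^p$ so small that $b_P\ne0$ for every standard $P\in\cP$. For the other $P$, including $M$, we have $b_P=0$. Take $V=E_1$ in \eqref{cuspcount}. By Step 2, Lemma \ref{sign} and \eqref{growth},
\[
(-1)^{q(M)}c_P(V)\,b_P(r)>0
\]
for each standard $P\in\cP$ of largest dimension, and these terms dominate. So $(-1)^{q(M)}a_M(V,r)<0$ for large $r$. This contradicts (D).

Thus $\cP=\emptyset$, which says that (c) fails. Now all the $b_P$ vanish, for every $U^p$. Hence $a_M(V,r)=0$ for every regular $V$, and (b) fails by (D).

\emph{Step 4: (e) fails.} By (F), it suffices to show that $\sum(-1)^jH^j_\cusp(L,W)$ has zero $\eta$-part whenever $W$ is regular and $\eta^P=\chi$. If $L$ is equal-rank, a nonzero $\eta$-part would give $\eta$ positive mass, and this is excluded by Step 3.

Suppose that $L$ is not equal-rank. Let $K_\infty\subset L(\R)$ be maximal compact, and let $\mathfrak p$ be the tangent space of $D_L/A_L(\R)^\circ$. Each $\kappa\in K_\infty$ centralizes a maximal torus, and so fixes a nonzero vector in $\mathfrak p$. Thus $\sum(-1)^j\bigwedge^j\mathfrak p=0$ as a virtual representation of $K_\infty$. The relative Lie algebra cohomology of each $\pi_\infty\otimes W$ therefore has Euler characteristic zero.

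\emph{Step 5: (d) fails.} Give $M(\Af)/U^p$ the discrete topology. The chains of the $U_p$-covering $M(\Q)\backslash(D_M\times M(\Af)/U^p)$ of $[M]_U$ carry an action of $\cH_M$. They are homotopy equivalent to a bounded complex of finite free $\Z[U_p]$-modules. So for $h\in\cH_M\otimes\Lambda$,
\[
\sum_i(-1)^i\tr\big(h\mid H^i([M]_U,V)\big)=\sum_{u\in U_p}a_u(h)\tr(u\mid V),
\]
a finite sum whose coefficients $a_u(h)\in\Lambda$ do not depend on $V$.

Fix $s\ge1$. The root values of the elements of $U_p$ are units in a fixed finite extension of $\Q_p$. By \eqref{En}, $\tr(u\mid E_n)\equiv1\pmod{p^s}$ for all $u\in U_p$, once $n$ is sufficiently divisible. The alternating traces for $V$ and for $V\otimes E_n$ are then congruent modulo $p^s$, for every $h$.

Choose $t\in\cH_M\otimes\Lambda$ with $\chi(t)=1$ that is killed by the other eigensystems occurring in these two modules. Replacing $h$ by $ht^{p^j}$ and letting $j\to\infty$ gives the same congruence on the $\chi$-parts. For large $n$, the trace for $V\otimes E_n$ is zero by Step 4. As $s$ is arbitrary, the trace for $V$ is zero too.
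\end{proof}

\subsection{Enlarging the center}\label{center}
Let $M$ be normal in a connected reductive group $M'$, with $M'/M$ a torus that is compact over $\R$. By \S\ref{hecke}, extension by zero embeds $\cH_M$ in $\cH_{M'}$. We claim that, up to enlarging $S$, \emph{an eigensystem of $M$ has positive mass if and only if it is the restriction of one of positive mass on $M'$.}

Indeed $D_{M'}=D_M$. For $U'$ small enough, its image meets $(M'/M)(\Q)$ trivially. Each $M(\Af)$-orbit on $M'(\Af)/U'$ then has stabilizer $M(\Q)$ in $M'(\Q)$. So $[M']_{U'}$ is a finite disjoint union of spaces $[M]_{M\cap gU'g^{-1}}$, one of which has $g=1$. Enlarge $S$ so that all the $g$ are integral outside $S$. Then
\[
\sum_{\chi'|_{\cH_M}=\chi}e(U',k,\chi')=\sum_ge(M\cap gU'g^{-1},k,\chi).
\]
For $U'_p$ pro-$p$, all nonzero terms have the same sign. The claim follows.

\section{Lifting to cusp forms}\label{seccusp}

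We return to the notation of \S\ref{secfix}. Let $\chi$ be an eigensystem of positive mass for $H$, and put $\psi=\chi^G$.

\subsection{The terms of the Lefschetz formula}\label{terms}
Let $V$ be a representation of $\tG$ over $\Q$, and let $[H_\theta]_U$ be one of the pieces of $Y_\theta$. The element $\theta$ acts trivially on the cohomology of $V^\theta$. On the cohomology of $V/V^\theta$ it satisfies the $p$th cyclotomic polynomial, which is irreducible over $\Lambda[1/p]$. So for any eigensystem $\chi'$,
\begin{equation}\label{term}
\Lef(\theta,H^*([H_\theta]_U,V)_{\chi'})=e(U,W_\theta,\chi'),\qquad W_\theta=V^\theta-\tfrac1{p-1}\,V/V^\theta .
\end{equation}
The character of $W_\theta$ is $u\mapsto\frac1{p-1}\sum_{j=1}^{p-1}\tr(\theta^ju\mid V)$. Its dimension is $\tr(\sigma\mid V)$.

The $G(\Q_\ell)$-conjugacy class of $\sigma$ is open in $J(\Q_\ell)$. So if $K_\ell$ is small enough, every $\theta$ that occurs is $G(\Q_\ell)$-conjugate to $\sigma$. We fix $K^p$ so small that this holds for all $\ell\ne p$, and that $\mu((K^p)^\sigma,\chi)\ne0$.

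Then $H_\theta$ is an inner form of $H$ that is isomorphic to $H$ at all places except possibly $p$ and $\infty$. Let $r_\theta$ be its $\Q_p$-rank. The ratio of the Kottwitz signs of $H_\theta$ and $H$ is $(-1)^{q(H_\theta)-q(H)}$ at $\infty$, and $(-1)^{r_\theta-r_\sigma}$ at $p$. By the product formula \cite{Kottwitz},
\begin{equation}\label{kottwitz}
(-1)^{q(H_\theta)+r_\theta}\ \text{ is independent of $\theta$.}
\end{equation}

\begin{prop}\label{charzero}
Let $G$ be reductive, and suppose that $\tr(\sigma\mid V)\ne0$. Then
\[
\Lef(\sigma,H^*([G]_{K^pK_p},V)_\psi)\neq0
\]
for all sufficiently small $\sigma$-stable $K_p$.
\end{prop}
\begin{proof}
Take $K_p$ pro-$p$, and so small that every $\theta$ is also conjugate to $\sigma$ at $p$. By Theorem \ref{exact}(b), \eqref{term} and Lemma \ref{mu}(a), the Lefschetz number is $\tr(\sigma\mid V)$ times a sum of terms $\mu(U^p,\chi')/\vol(U_p)$. By Lemma \ref{mu}(b) and \eqref{kottwitz}, the nonzero terms have the same sign. The term belonging to $[H]_{K^\sigma}$ and $\chi$ is nonzero.
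\end{proof}

So $\psi$ occurs in characteristic zero, even with trivial coefficients. It remains to find a cusp form.

\begin{prop}\label{building}
If $G$ and $H$ are semisimple, then $\psi=\chi_\Pi$ for a cohomological cuspidal $\Pi$ of regular weight with $\Pi\circ\sigma\simeq\Pi$.
\end{prop}
\begin{proof}
Let $\cB$ be the barycentric subdivision of the building of $G(\Q_p)$. The group $\tG(\Q_p)$ acts on it, and the stabilizer of a simplex fixes that simplex pointwise. Let $\cB_d$ be the set of $d$-simplices, and let $X_d$ be the space of \S\ref{fixed} for $\Omega_p=\cB_d$. Put
\[
I(V)=\sum_d(-1)^d\Lef(\sigma,H^*(X_d,V)_\psi).
\]
This is additive in $V$, so it makes sense for virtual $V$.

\emph{Step 1: choice of $V$.} The stabilizers of simplices are usually not pro-$p$. We choose $V$ so that Lemma \ref{mu}(a) still applies. Let $c$ be a common multiple of the orders of the torsion elements of $G(\Q_p)$, and let $\iota$ be a faithful representation of $\tG$ over $\Q$. The function
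\[
g\mapsto\det\big(1+\iota(g)^p+\iota(g)^{2p}+\dots+\iota(g)^{(c-1)p}\big)
\]
is an integral symmetric polynomial in the eigenvalues of $\iota(g)$. So it is the character of a virtual representation $R$ over $\Q$. It is nonzero when $g^p=1$, and zero when $g^{pc}=1$ and $g^p\ne1$.

Put $V=R\otimes E_n$, with $n$ a large multiple of $p$. By \S\ref{local}, $V$ is a difference of regular representations and $\tr(\sigma\mid V)\neq0$. The character of $W_\theta$ vanishes at every $u\ne1$ in $H_\theta(\Q_p)$ of finite order prime to $p$.

\emph{Step 2: $I(V)\ne0$.} By Theorem \ref{exact}(b), \eqref{term} and Lemma \ref{mu}(a),
\[
I(V)=\tr(\sigma\mid V)\sum_\theta\Big(\sum_s\frac{(-1)^{\dim s}}{\vol(U_s)}\Big)\Big(\sum_{U^p}\ \sum_{(\chi')^G=\psi}\mu(U^p,\chi')\Big).
\]
Here $s$ runs over the $H_\theta(\Q_p)$-orbits of simplices of $\cB^\theta$, and $U_s$ is the stabilizer. The groups $U^p$ are stabilizers for the $H_\theta(\Af^p)$-orbits on $(G(\Af^p)/K^p)^\theta$, one for each orbit. All the sums are finite by \S\ref{fixed}.

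The subcomplex $\cB^\theta$ is nonempty and convex, hence contractible. By \cite{BH}, the semisimple group $H_\theta(\Q_p)$ contains a torsion-free cocompact lattice $\Gamma$. The first bracket is the Euler characteristic of $\Gamma\backslash\cB^\theta$, that is, of $\Gamma$, divided by the covolume of $\Gamma$. By Serre \cite[\S3.4]{Serre}, the Euler characteristic of such a lattice is nonzero and has sign $(-1)^{r_\theta}$.

The second bracket is zero or has sign $(-1)^{q(H_\theta)}$, and it is nonzero for $\theta=\sigma$. By \eqref{kottwitz} there is no cancellation, so $I(V)\ne0$. We may therefore replace $V$ by a genuine regular representation of $\tG$ with $I(V)\ne0$.

\emph{Step 3: Eisenstein classes do not contribute.} Let $C$ be the $K^p$-invariants of the Eisenstein complex in (F). The chains of $\cB$ form a projective resolution of the trivial smooth representation of $G(\Q_p)$. We claim that the double complex $\Hom_{G(\Q_p)}(\C[\cB_\bullet],C)$ is acyclic.

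By (F) and Frobenius reciprocity, it suffices to show that $\Ext^*_{L(\Q_p)}(\C,\pi'_p)=0$ for each $(P,w)\in\cE$ and each $\pi'$ contributing to $H^*_\cusp(L,V_w)$. The torus $A_L$ acts on $V_w$ by the character $\xi=-\nu_w-\rho|_{A_L}$. This is nontrivial, because $\nu_w$ lies in the closed positive chamber and $\rho|_{A_L}$ lies in the open one. The central character of $\pi'$ has absolute value $|\xi|^{-1}$ on $A_L(\A)$. It is therefore nontrivial on $A_L(\Q_p)$, and the $\Ext$ groups vanish.

So there is a spectral sequence, equivariant for $\sigma$ and $\cH_G$, that starts from the groups $H^j_{\mathrm{Eis}}(X_d,V)$ and converges to zero. These groups contribute zero to $I(V)$. Hence $\sigma$ has nonzero trace on some $H^j_\cusp(X_d,V)_\psi$. This space is a sum of isotypic parts, indexed by cuspidal $\Pi$ of regular weight with $\chi_\Pi=\psi$. The automorphism $\sigma$ permutes these parts, so it must preserve one of them.
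\end{proof}

\begin{prop}\label{inner}
Suppose that $G$ is semisimple, that $\sigma$ is inner over $\overline\Q$, and that $H(\R)$ has a compact maximal torus. Then $\psi$ has positive mass, after enlarging $S$.
\end{prop}
\begin{proof}
Choose a maximal $\Q$-torus $T\subset H$ with $T(\R)$ compact. One exists because the rational points are dense in $\mathrm{Lie}\,H(\R)$. It is maximal in $G$, and $\sigma$ is conjugation by some $t\in T(\overline\Q)$ that is rational modulo the center $Z$ of $G$.

Put $G'=(G\times T)/Z$, with $Z$ embedded diagonally. The element $s=(t,t)$ lies in $G'(\Q)$, has order $p$, and induces $\sigma$ on $G$. Its centralizer $H'=(H\times T)/Z$ is connected. Enlarge $S$ to suit $G'$ and so that $s$ is integral outside $S$. By \S\ref{center}, $\chi$ extends to an eigensystem $\chi'$ of positive mass for $H'$.

The lift $\psi'$ of $\chi'$ extends $\psi$. Indeed $H'(\Z_\ell)$ surjects onto $(G'/G)(\Z_\ell)$ for $\ell\notin S$, so restriction of kernels commutes with extension by zero.

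Apply Proposition \ref{charzero} to $G'$, with the regular representation $V=E_p$. Conjugation by $s$ acts on $H^*(G',V)$ as translation by $s\in G'(\Af)$ does. So $\psi'$ satisfies condition (e) of Theorem \ref{mass}, and has positive mass. By \S\ref{center}, so does $\psi$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be semisimple, let $H=G^\sigma$ be connected, and suppose that $H(\R)$ has a compact maximal torus. Let $\chi$ be an eigensystem for $H$ satisfying any of the conditions of Theorem \ref{mass}. Then, after enlarging $S$, we have $\chi^G=\chi_\Pi$ for a cohomological cuspidal representation $\Pi$ of $G$ of regular weight. If $H$ is semisimple, one can take $\Pi\circ\sigma\simeq\Pi$.
\end{theorem}
\begin{proof}
If $H$ is semisimple, use Proposition \ref{building}. If $\sigma$ is inner, use Proposition \ref{inner} and Theorem \ref{mass}. Suppose that neither holds.

Let $G_1$ be the product of the geometric simple factors of $G$ that $\sigma$ preserves and acts on by inner automorphisms. Let $G_2$ be the product of the other factors. Both are defined over $\Q$. Write $\sigma=\sigma_1\sigma_2$, where $\sigma_i$ agrees with $\sigma$ on $G_i$ and is trivial on the other factor.

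The fixed subalgebra of $\sigma$ in $\mathrm{Lie}\,G_2$ is semisimple. This is clear for cyclically permuted factors. For outer automorphisms of prime order it follows from \cite[Theorem 8.6, Proposition 8.6]{Kac}. In particular, both $\sigma_i$ have order $p$.

The group $M=G^{\sigma_2}$ equals $G_1G_2^\sigma$, and it contains the connected group $H$. So $M=G_1H$, which is connected and semisimple. The automorphism $\sigma_1$ of $M$ is inner, with fixed subgroup $H$.

Let $\br_1$ and $\br_2$ be the homomorphisms attached to $(M,\sigma_1)$ and $(G,\sigma_2)$. By \S\ref{hecke}, $\sigma_1$ acts trivially on $\cH_G$ and $\cH_M$. Hence $\br_1(\br_2(h))=\br(h)^p$. By Proposition \ref{inner}, the eigensystem $\chi^{1/p}\circ\br_1$ of $M$ has positive mass. Its lift to $G$ is $\chi\circ\br$. Proposition \ref{building}, applied to $(G,\sigma_2)$, completes the proof.
\end{proof}

In the First Main Theorem, $H(F_\infty)$ has a compact maximal torus because $\pi_\infty$ is square-integrable, and $\chi_\pi$ satisfies condition (b) of Theorem \ref{mass}. So that theorem is a special case of Theorem \ref{main}.

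\end{document}
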